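\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rv}{{\rm v}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\hD}{\widehat D}

\begin{document}

\title[A heat flow proof of the rectifiability of singular sets]
{A Heat Flow Proof of the Rectifiability of Singular Sets
under Lower Ricci Curvature Bounds}
\author{Claude}
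\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X^n$ be a noncollapsed Gromov--Hausdorff limit of manifolds with Ricci
curvature bounded below. Cheeger, Jiang and Naber proved that the quantitative
strata of $X^n$ satisfy $\Vol(B_r(S^k_{\epsilon,r}))\le Cr^{n-k}$, that each
singular stratum $S^k$ is $k$-rectifiable, and that at $\cH^k$-almost every
point of $S^k$ all tangent cones are $k$-symmetric. We give a short proof of
these statements, valid on every noncollapsed $\RCD$ space.

The proof has three steps. Sharp cone-splitting follows from the Bakry--Ledoux
inequality and the parallelogram law. Nondegeneration of splitting maps follows
from an elementary lemma on products of contractions of Hilbert spaces. The
volume bound and rectifiability then follow from one stopping time argument on a
ball of almost maximal weighted density. We use no neck regions, entropy,
transformation theorem or Reifenberg theorem.
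\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}\label{s:intro}

Let $n\ge2$, and let $(X,d,p)$ be a pointed Gromov--Hausdorff limit of complete
Riemannian manifolds with
\begin{equation}\label{e:limit}
\Ric_{M^n_i}\ge-(n-1)\,,\qquad \Vol(B_1(p_i))\ge\rv>0\,.
\end{equation}
Our purpose is to give a short proof of the structure theorem of Cheeger, Jiang
and Naber \cite{CJN} for the singular set of $X$. Write $\m=\cH^n$ for the
volume measure. By volume convergence \cite{CC97} and the stability of the
$\RCD$ condition \cite{GMS},
\begin{equation}\label{e:standing}
(X,d,\m)\ \text{is an $\RCD(-(n-1),n)$ space}\,,\qquad \m(B_1(p))\ge\rv\,.
\end{equation}
From now on we assume only \eqref{e:standing}. This treats manifolds and their
limits together. We fix an integer $0\le k\le n-1$ and a number $\epsilon>0$.

\subsection{The classical stratification}
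A metric space is \emph{$k$-symmetric} if it is isometric to $\R^k\times C(Z)$
for some metric cone $C(Z)$. Following Cheeger and Colding, put
\[
S^k:=\{x\in X:\ \text{no tangent cone at $x$ is $(k+1)$-symmetric}\}\,.
\]
The Hausdorff dimension of $S^k$ is at most $k$; see \cite{CC97}, and
\cite{DPG18} for $\RCD$ spaces.

\subsection{The quantitative stratification}
The following sets were introduced by Cheeger and Naber \cite{CN}.

\begin{definition}
A ball $B_s(x)$ is \emph{$(k,\epsilon)$-symmetric} if
$d_{GH}(B_s(x),B_s(x'))<\epsilon s$, where $x'$ is a vertex of some cone
$\R^k\times C(Z)$. For $0<r<1$, put
\[
S^k_{\epsilon,r}:=\{x\in B_1(p):\ B_s(x)\text{ is not $(k+1,\epsilon)$-symmetric
for any }s\in[r,1)\}\,,
\]
and put $S^k_\epsilon=S^k_{\epsilon,0}:=\bigcap_{r>0}S^k_{\epsilon,r}$.
\end{definition}

These sets are relatively closed in $B_1(p)$ and increase with $r$. An
elementary compactness argument gives
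\begin{equation}\label{e:union}
S^k\cap B_1(p)=\bigcup_{\epsilon>0}S^k_\epsilon\,;
\end{equation}
see \cite{CN,ABS}. Those papers bound the volume of $B_r(S^k_{\epsilon,r})$ by
$C_\eta r^{n-k-\eta}$ for every $\eta>0$.

\subsection{Main results on the quantitative stratification}
For limit spaces, the next three theorems are Theorems 1.7, 1.9 and 1.12 of
\cite{CJN}. We call a set \emph{$k$-rectifiable} if, up to an $\cH^k$-null set,
it is a countable union of Borel sets each of which is bi-Lipschitz equivalent
to a subset of $\R^k$.

\begin{theorem}[Volume bound]\label{t:volume}
Assume \eqref{e:standing}. There is $C=C(n,\rv,\epsilon)$ such that for
$0<r<1$,
\begin{equation}\label{e:volume}
\m\big(B_r(S^k_{\epsilon,r})\big)\le C\,r^{n-k}\,.
\end{equation}
Moreover, for $z\in X$ and $r\le t\le1$, an $r$-separated subset of
$S^k_{\epsilon,r}\cap B_t(z)$ has at most $C(t/r)^k$ points.
\end{theorem}

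\begin{theorem}[Structure of $S^k_\epsilon$]\label{t:eps}
Assume \eqref{e:standing}. There is $C=C(n,\rv,\epsilon)$ such that
\[
\m\big(B_r(S^k_\epsilon)\big)\le Cr^{n-k}\quad(0<r<1)\,,\qquad
\cH^k(S^k_\epsilon)\le C\,.
\]
The set $S^k_\epsilon$ is $k$-rectifiable, and at $\cH^k$-a.e.\ point of
$S^k_\epsilon$ every tangent cone is $k$-symmetric.
\end{theorem}

\subsection{Results for the classical stratification}

\begin{theorem}[Structure of $S^k$]\label{t:classical}
Assume \eqref{e:standing}. Then $S^k$ is $k$-rectifiable, and at $\cH^k$-a.e.\
point of $S^k$ every tangent cone is $k$-symmetric.
\end{theorem}

\begin{remark}
The applications in \cite{CJN} to manifold structure, uniqueness of tangent
cones and two-sided Ricci bounds are short deductions from these theorems and
from earlier work. The neck structure and neck decomposition theorems of
\cite{CJN} have further uses, such as packing estimates for balls of unequal
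radii. We bypass those theorems and do not reprove them.
\end{remark}

\subsection{Relation to earlier work}
No result of \cite{CJN} is used below, but the overall plan comes from that
paper, which in turn builds on \cite{NV,JN}. One bounds the error of a splitting
\emph{linearly} by the pinching at $k+1$ independent points. One sums the errors
over scales by Fubini's theorem. One then obtains a map to $\R^k$ that is
bi-Lipschitz on a large set, and uses it to improve an assumed density bound.
The monotonicity of heat averages of $|\nabla f|^2$ is also exploited in
\cite[Section 8]{CJN}. What we change is the proof of each step.

\begin{enumerate}
\item Theorem \ref{t:sharp} replaces the local entropy and the Poisson
regularization of the squared distance \cite[Sections 4.6 and 6]{CJN}. It is a
direct computation with the squared distance itself.
\item Lemma \ref{l:hilbert} and a compactness argument replace the spectral
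analysis on cones, the Hessian decay estimates, the transformation theorem and
the telescoping estimate \cite[Sections 7 and 8]{CJN}.
\item Section \ref{s:density} replaces the two neck theorems
\cite[Sections 9 and 10]{CJN}. It needs no lower Ahlfors bound, no induction on
scales and no induction on the volume ratio.
\end{enumerate}

Several other ideas have precedents. Regularized distance functions go back to
\cite{CC96}. Solutions of the heat equation serve as splitting maps for Ricci
flows in \cite{Bam,Gia,FL}. That equality in the Bakry--\'Emery estimate forces
a splitting is shown in \cite{AmBS}. Lemma \ref{l:hilbert} is a relative of the
avalanche principle of Goldstein and Schlag \cite{GS}; see also \cite{DK}.
Stopping at balls of low density is standard in quantitative rectifiability
\cite{DS}. Other simplifications of the covering arguments of \cite{NV}, for
Euclidean problems, appear in \cite{AKN,DF}. In the $\RCD$ setting, the methods
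of \cite{CJN} were developed for the stratum $k=n-1$ in \cite{BNS}, and
transformation theorems were proved in \cite{BNS,HH}. The preprint \cite{OAI}
proves a linear pinching estimate near regular points, using Poisson
regularization and the dimensional Bochner inequality.

\subsection{The remainder of the paper}
In Section \ref{s:modulo} we state the Density Theorem and deduce the results
above from it. Section \ref{s:prelim} lists the background that we quote.
Section \ref{s:outline} introduces splitting maps and outlines the argument. The
three steps are carried out in Sections \ref{s:sharp}, \ref{s:nondeg} and
\ref{s:density}.

\section{Proofs of the stratification theorems modulo the Density Theorem}
\label{s:modulo}

\subsection{The Density Theorem}
We call the numbers $r_j:=2^{-j}$, $j\ge0$, \emph{dyadic}. Part (1) of the next
theorem says that a measure on the quantitative stratum attains its largest
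$k$-dimensional density, up to a constant, near the smallest scale.

\begin{theorem}[Density Theorem]\label{t:density}
There are $c>0$ and a dyadic $\delta<1$, depending only on $n,\rv,\epsilon$,
with the following property. Let $0\le r\le\delta$, and let $\mu$ be a nonzero
finite Borel measure concentrated on $S^k_{\epsilon,r}$. Suppose that
\[
M:=\sup\big\{r_j^{-k}\mu(B_{r_j}(z)):\ z\in X,\ r\le r_j\le\delta\big\}<\infty\,.
\]
\begin{enumerate}
\item If $r>0$, then $\mu(B_t(z))\ge cMt^k$ for some $z\in X$ and
$t\in[r,r/c]$.
\item If $r=0$, there is a Borel set $G\subset S^k_\epsilon$ with $\mu(G)>0$
that is bi-Lipschitz equivalent to a subset of $\R^k$, and at every point of
which all tangent cones are $k$-symmetric.
\end{enumerate}
\end{theorem}

\subsection{Proofs of the stratification theorems}

\begin{proof}[Proof of Theorem \ref{t:volume}]
For $r>\delta$ everything follows from volume comparison, so let $r\le\delta$.
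Let $F\subset S^k_{\epsilon,r}$ be nonempty and $r$-separated, and let $\mu$ be
$r^k$ times the counting measure on $F$. A ball of radius at most $r/c$ contains
at most $C$ points of $F$, so Theorem \ref{t:density}(1) gives $M\le C$. This is
the asserted count for dyadic $t\in[r,\delta]$. The remaining $t\in[r,1]$ follow
by doubling. If $F$ is maximal, then the balls $B_{2r}(x)$, $x\in F$, cover
$B_r(S^k_{\epsilon,r})$. There are at most $Cr^{-k}$ of them, and each has
volume at most $C(n)r^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:eps}]
Since $S^k_\epsilon\subset S^k_{\epsilon,r}$, the volume bound follows from
\eqref{e:volume}. Letting $r\to0$ in the counting statement gives
\begin{equation}\label{e:upper}
\cH^k(S^k_\epsilon\cap B_t(z))\le Ct^k\qquad(z\in X,\ 0<t\le1)\,.
\end{equation}
In particular $\cH^k(S^k_\epsilon)\le C$. Call a Borel subset of $S^k_\epsilon$
\emph{good} if it is bi-Lipschitz equivalent to a subset of $\R^k$ and all
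tangent cones at its points are $k$-symmetric. Among countable unions of good
sets, choose one, $U$, of maximal $\cH^k$ measure. Suppose the restriction $\mu$
of $\cH^k$ to $S^k_\epsilon\setminus U$ is nonzero. By \eqref{e:upper}, Theorem
\ref{t:density}(2) applies to $\mu$. It gives a good set of positive
$\mu$-measure, which contradicts maximality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:classical}]
Cover $X$ by countably many unit balls, each with its own value of $\rv$. In
each, apply \eqref{e:union} and Theorem \ref{t:eps} with $\epsilon=1/i$,
$i=1,2,\dots$.
\end{proof}

\section{Preliminaries}\label{s:prelim}

\subsection{Rescaling and blow-up sequences}
Write $d_x=d(x,\cdot)$. To \emph{rescale by} $t\le1$ is to replace $d$ and $\m$
by $t^{-1}d$ and $t^{-n}\m$. The result is an $\RCD(-\kappa,n)$ space with
$\kappa=(n-1)t^2$. The letter $\kappa\in[0,n-1]$ always denotes the curvature
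parameter of the space at hand, so $\kappa=n-1$ on $X$ itself. The
Bishop--Gromov inequality and \cite[Corollary 2.14]{DPG18} give
\begin{equation}\label{e:BG}
\m(B_s(x))\le C(n)s^ne^{C(n)s}\quad(s>0)\,,\qquad
\m(B_s(x))\ge c(n,\rv)s^n\quad(x\in B_2(p),\ s\le2)\,.
\end{equation}

A \emph{blow-up sequence} consists of spaces $(X_i,p_i)$ satisfying
\eqref{e:standing}, pointed at $x_i\in B_1(p_i)$ and rescaled by factors
$t_i\to0$. We pass to subsequences without comment. By
\cite[Theorem 1.2]{DPG18}, a blow-up sequence converges in the pointed measured
Gromov--Hausdorff sense to an $\RCD(0,n)$ space $(X_\infty,d,\cH^n,x_\infty)$.
Along such a sequence, distances and functions refer to the rescaled metrics,
while the strata refer to the original ones.

\subsection{Cones and splittings}
Let $(Y,d,\cH^n)$ be an $\RCD(0,n)$ space. We write $o$ for the vertex of
$C(Z)$, and we use the following rigidity statements.

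\begin{enumerate}
\item[(R1)] If $s^{-n}\cH^n(B_s(y))$ is independent of $s$, then $Y$ is a metric
cone with vertex $y$ \cite{DPG16}. In particular, tangent cones of noncollapsed
$\RCD$ spaces are metric cones with vertex at the base point \cite{CC97,DPG18}.
\item[(R2)] If $Y=\R^m\times Y'$ and $Y'$ contains a line, then $Y$ splits off
$\R^{m+1}$ \cite{Gi13}, \cite[Lemma 1.20]{ABS}.
\item[(R3)] If $Y=\R^m\times Y'$ is a cone with vertex $(w,o)$, then $Y'=C(Z)$
is a cone with vertex $o$. If $m$ is maximal, every vertex of $Y$ lies in
$\R^m\times\{o\}$ \cite{CN}, \cite[Proposition 1.18]{ABS}.
\item[(R4)] If $g^1,\dots,g^m$ are harmonic on $Y$ and
$\langle\nabla g^\alpha,\nabla g^\beta\rangle=\delta^{\alpha\beta}$ a.e., then
$Y=\R^m\times Y'$, and $(g^1,\dots,g^m)$ is the projection onto $\R^m$
\cite[Lemma 1.21 and its proof]{ABS}.
\end{enumerate}

The definition of the quantitative strata enters only through the next lemma.

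\begin{lemma}[Limits of points of the strata]\label{l:strata}
Along a blow-up sequence, let $z_i\to z\in X_\infty$, where
$z_i\in S^k_{\epsilon,\theta_it_i}$ and $\theta_i\to0$. Then $X_\infty$ does not
split off $\R^{k+1}$. If $X_\infty=\R^k\times C(Z)$, then
$z\in\R^k\times\{o\}$.
\end{lemma}

\begin{proof}
Suppose a tangent cone at $z$ splits off $\R^{k+1}$. By (R1) and (R3), some ball
$B_s(z)$ is $(k+1,\epsilon/2)$-symmetric. Then $B_s(z_i)$ is
$(k+1,\epsilon)$-symmetric for large $i$. Its original radius $st_i$ lies in
$[\theta_it_i,1)$, which is a contradiction. So no tangent cone at $z$ splits
off $\R^{k+1}$, and the first assertion follows. For the second, a point of
$C(Z)\setminus\{o\}$ is interior to a ray, so each of its tangent cones contains
a line. Now apply (R2).
\end{proof}

\subsection{Heat flow estimates}
Let $P_t$ be the heat semigroup and $\rho_t(x,z)$ its kernel. For a measure
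$\sigma$, put $P_t\sigma(x)=\int\rho_t(x,z)\,d\sigma(z)$. In this subsection
$C=C(n)$. By \cite[Theorem 1.2 and Corollary 1.2]{JLZ}, for $0<t\le4$,
\begin{equation}\label{e:gauss}
\rho_t(x,z)\ge\frac{e^{-d(x,z)^2/3t}}{C\,\m(B_{\sqrt t}(x))}\,,\qquad
\rho_t(x,z)+\sqrt t\,|\nabla_x\rho_t(x,z)|\le
\frac{C\,e^{-d(x,z)^2/5t}}{\m(B_{\sqrt t}(x))}\,.
\end{equation}
Comparing the two bounds, we get for $0<t\le2$
\begin{equation}\label{e:double}
\Big(1+\frac{d(x,z)}{\sqrt t}\Big)\rho_t(x,z)+\sqrt t\,|\nabla_x\rho_t(x,z)|
\le C\rho_{2t}(x,z)\,.
\end{equation}

Let $\cF$ be the space of locally Lipschitz functions $f$ such that
$|\nabla f|$ grows at most linearly. Let $f\in\cF$, let $F$ be a Borel function
of at most linear growth, and let $0<t\le1$. Then
\begin{align}
|\nabla P_tf|^2+\frac{2t}{n}(\Delta P_tf)^2&\le e^{2\kappa t}P_t|\nabla f|^2\,,
\label{e:BL}\\
|\nabla P_tf|&\le e^{\kappa t}P_t|\nabla f|\,,\label{e:BE}\\
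P_t(f^2)-(P_tf)^2&\le Ct\,P_t|\nabla f|^2\,,\label{e:P}\\
t\,|\nabla P_tF|^2&\le C\big(P_t(F^2)-(P_tF)^2\big)\,.\label{e:RP}
\end{align}
Here \eqref{e:BL} is the Bakry--Ledoux inequality \cite{BL,EKS}, and
\eqref{e:BE} is from \cite{Sav}. The Poincar\'e inequality \eqref{e:P} and its
reverse \eqref{e:RP} are from \cite{AGS}. These inequalities hold almost
everywhere, and \eqref{e:P} holds everywhere because both sides are continuous.
The references treat $f\in W^{1,2}$ and $F\in L^2$. The stated versions follow
on multiplying by Lipschitz cutoffs, since \eqref{e:gauss} controls the tails.

By \eqref{e:gauss}, $P_td_x^2\le2d_x^2+Ct$. Hence \eqref{e:BL} shows that for
$0<t\le r^2\le1$,
\begin{equation}\label{e:growth}
|\nabla f|\le1+d_x/r\quad\Longrightarrow\quad
|\nabla P_tf|+\sqrt t\,|\Delta P_tf|\le C(1+d_x/r)\,.
\end{equation}
In particular, $P_t$ preserves $\cF$.

\subsection{Laplacian comparison and $W^{1,2}$-convergence}
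Put $b_y:=d_y^2/2$. Then $b_y\in\cF$ and $|\nabla b_y|^2=d_y^2=2b_y$ a.e. By
\cite{Gi15} and the inequality $s\coth s\le1+s^2$, the distributional Laplacian
of $b_y$ is a Radon measure with
\begin{equation}\label{e:lap}
\Delta b_y\le(n+\kappa d_y^2)\,\m\,.
\end{equation}

We also use \cite[Theorems 4.2 and 4.4]{AH} in the following form.
\begin{enumerate}
\item[(W)] Along a blow-up sequence, suppose that $g_i$, $|\nabla g_i|$ and
$\Delta g_i$ are bounded in $L^2(B_R(x_i))$ for each $R$. Then a subsequence
converges in $L^2_{\rm loc}$ to a function $g$. Moreover,
$|\nabla g_i|^2\to|\nabla g|^2$ in $L^1_{\rm loc}$, and $\Delta g_i\to\Delta g$
weakly in $L^2_{\rm loc}$.
\end{enumerate}

\section{Outline of proof of the Density Theorem}\label{s:outline}

\subsection{Splitting maps}
For $x\in X$ and $0<r\le1$, define a Hilbert seminorm on $\cF$ by
\[
\|f\|_{x,r}^2:=e^{2\kappa r^2}\,P_{r^2}|\nabla f|^2(x)\,.
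\]
By \eqref{e:BL}, $\|P_{r^2-s^2}f\|_{x,s}\le\|f\|_{x,r}$ for $s<r$. So the heat
flow is a contraction from each scale to the smaller ones. The losses over one
and over two dyadic steps are the nonnegative quadratic forms
\begin{align*}
D_{x,r}(f)&:=\|f\|_{x,r}^2-\|P_{3r^2/4}f\|_{x,r/2}^2\,,\\
\hD_{x,r}(f)&:=\|f\|_{x,r}^2-\|P_{15r^2/16}f\|_{x,r/4}^2
=D_{x,r}(f)+D_{x,r/2}(P_{3r^2/4}f)\,.
\end{align*}
All of these are unchanged if $d$, $r$ and $f$ are divided by the same number.

\begin{definition}[Splitting map]\label{d:split}
A map $\ell=(\ell^1,\dots,\ell^k)\in\cF^k$ is a \emph{$(K,a)$-splitting at
$(x,r)$} if for all $\xi\in\R^k$:
\begin{enumerate}
\item $|\nabla(\xi\cdot\ell)|\le K|\xi|(1+d_x/r)$;
\item $\|\xi\cdot\ell\|_{x,r}\ge|\xi|/K$;
\item $\hD_{x,r}(\xi\cdot\ell)\le a\,\|\xi\cdot\ell\|_{x,r}^2$.
\end{enumerate}
We call $a$ the \emph{error} of the splitting.
\end{definition}

The case $k=0$ is allowed throughout, with $\R^0$ a point.

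\subsection{The three steps}
In Section \ref{s:sharp} we define a pinching $\cE(y,r)\ge0$ whose sum over the
dyadic scales is bounded. Wherever a measure has definite $k$-dimensional
density, we construct a splitting whose error is bounded linearly by the average
pinching.

In Section \ref{s:nondeg} we show that at a point of the stratum at most $k$
independent functions have small loss $D$. Suppose there are splittings at all
scales, and the sum of their errors is small. Then the heat flow of the
\emph{first} splitting stays close to all the later ones and loses almost no
norm. It therefore separates points of the stratum.

In Section \ref{s:density} we weight $\mu$ by an exponential of the pinching
accumulated so far, and we choose a ball of almost maximal weighted density.
Inside this ball, the points that go on to accumulate a definite amount of
pinching have small density. So the first two steps apply at most points, until
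the density becomes low. The resulting map to $\R^k$ shows that the points where
this happens carry little mass.

\section{Sharp cone-splitting}\label{s:sharp}

\subsection{The pinching}
Put $\sigma_y:=(n+2\kappa d_y^2)\m-\Delta b_y$. By \eqref{e:lap},
\begin{equation}\label{e:sigma}
\kappa d_y^2\,\m\le\sigma_y\,,\qquad|n\m-\Delta b_y|\le\sigma_y\,.
\end{equation}
Testing against Lipschitz cutoffs shows that $\sigma_y(B_R(y))$ grows at most
exponentially in $R$. So we may integrate by parts against Gaussians and heat
kernels. Define
\[
\cE(y,r):=r^{-n}\int e^{-d_y^2/20r^2}\,d\sigma_y\,,\qquad
\Theta(y,r):=r^{-n}\int e^{-d_y^2/20r^2}\,d\m\,.
\]
Both are scale invariant. Integration by parts gives
\begin{equation}\label{e:E}
\begin{split}
\cE(y,r)&=r^{-n}\int\Big(n-\frac{d_y^2}{10r^2}+2\kappa d_y^2\Big)
e^{-d_y^2/20r^2}\,d\m\\
&=-r\,\partial_r\Theta(y,r)+2\kappa r^{-n}\int d_y^2\,e^{-d_y^2/20r^2}\,d\m\,.
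\end{split}
\end{equation}
In particular, $\cE$ is continuous in $y$.

\begin{lemma}\label{l:pinch}
The pinching has the following properties.
\begin{enumerate}
\item $\sum_{j\ge0}\cE(y,r_j)\le\Lambda=\Lambda(n)$ for all $y\in X$.
\item Along a blow-up sequence, if $y_i\to y$ and $\cE(y_i,1)\to0$, then
$X_\infty$ is a metric cone with vertex $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $r\le2$, \eqref{e:BG} gives $0\le\Theta\le C(n)$ and bounds the last
term of \eqref{e:E} by $C(n)r^2$. Hence $\int_0^2\cE(y,t)\,dt/t\le C(n)$. Since
$\cE(y,r)\le2^n\cE(y,t)$ for $r\le t\le2r$, the sum is bounded.

(2) By \eqref{e:BG}, the first line of \eqref{e:E} passes to the limit. So on
$X_\infty$, where $\kappa=0$, we have $\cE(y,1)=0$. Thus $\sigma_y=0$, and
$\Theta(y,\cdot)$ is constant. The function $V(s)=s^{-n}\m(B_s(y))$ is
nonincreasing, and
\[
\Theta(y,r)=\frac1{10}\int_0^\infty V(rt)\,t^{n+1}e^{-t^2/20}\,dt\,.
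\]
So $V$ is constant, and (R1) applies.
\end{proof}

\subsection{The linear estimate}
On an exact cone, the squared distance to a vertex gives equality in
\eqref{e:BL}. We show that in general the deficit is linear in the pinching, and
then take differences.

\begin{theorem}[Sharp cone-splitting]\label{t:sharp}
Let $x\in B_1(p)$, $0<r\le1$ and $y,y'\in B_{2r}(x)$. Then
\[
\hD_{x,r}\Big(\frac{b_y-b_{y'}}r\Big)\le C(n,\rv)\big(\cE(y,r)+\cE(y',r)\big)\,.
\]
\end{theorem}

\begin{proof}
Rescale so that $r=1$. Put $s=1/16$ and $\tau=15/16$, and consider the quadratic
form
\[
N(f):=e^{-2\kappa s}\hD_{x,1}(f)
=P_s\big(e^{2\kappa\tau}P_\tau|\nabla f|^2-|\nabla P_\tau f|^2\big)(x)\,.
\]
Since $d_y^2\le2d_x^2+8$, the bounds \eqref{e:BG} and \eqref{e:gauss} give
\begin{equation}\label{e:Psigma}
P_t\sigma_y(x)\le C\,\cE(y,1)\qquad(s\le t\le2)\,,
\end{equation}
and likewise for $y'$.

We first bound $N(b)$ from above, where $b=b_y$. Write
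\[
P_\tau b=b+n\tau-w\,,\qquad w=\int_0^\tau P_t(n\m-\Delta b)\,dt\,.
\]
By \eqref{e:sigma} and \eqref{e:double}, almost everywhere
\[
|w|\le\int_0^\tau P_t\sigma_y\,dt\,,\qquad
|\nabla w|\le C\int_0^\tau t^{-1/2}P_{2t}\sigma_y\,dt\,.
\]
Because $|\nabla b|^2=2b$, we have
\[
P_\tau|\nabla b|^2=2b+2n\tau-2w\,,\qquad
|\nabla P_\tau b|^2=|\nabla b-\nabla w|^2\ge2b-2d_y|\nabla w|\,.
\]
Therefore
\[
e^{2\kappa\tau}P_\tau|\nabla b|^2-|\nabla P_\tau b|^2
\le2n\tau+2|w|+2d_y|\nabla w|+C\kappa P_\tau d_y^2\,.
\]
Apply $P_s$ and evaluate at $x$. By \eqref{e:double},
$d_y\,\rho_s(x,\cdot)\le C\rho_{2s}(x,\cdot)$. Using this, the semigroup law,
\eqref{e:sigma} and \eqref{e:Psigma}, we obtain
\begin{equation}\label{e:Nup}
\begin{split}
N(b_y)&\le2n\tau+C\int_0^\tau\big(P_{s+t}\sigma_y(x)
+t^{-1/2}P_{2s+2t}\sigma_y(x)\big)\,dt+CP_1\sigma_y(x)\\
&\le2n\tau+C\,\cE(y,1)\,.
\end{split}
\end{equation}
The same bound holds for $y'$.

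Next we bound $N(h)$ from below, where $h=b_y+b_{y'}$. Put
$\cE=\cE(y,1)+\cE(y',1)$. By \eqref{e:sigma} and \eqref{e:Psigma},
$|P_1(\Delta h)(x)-2n|\le C\cE$. So \eqref{e:BL} and Jensen's inequality give
\begin{equation}\label{e:Nlow}
N(h)\ge\frac{2\tau}n\,P_s\big((\Delta P_\tau h)^2\big)(x)
\ge\frac{2\tau}n\big(P_1(\Delta h)(x)\big)^2\ge8n\tau-C\cE\,.
\end{equation}
By the parallelogram law, \eqref{e:Nup} and \eqref{e:Nlow},
\[
N(b_y-b_{y'})=2N(b_y)+2N(b_{y'})-N(h)\le C\cE\,.\qedhere
\]
\end{proof}

\subsection{The splitting associated to a measure}

\begin{proposition}\label{p:measure}
For each $\eta>0$ there is $K=K(\eta)\ge1$, depending also on $n$ and $\rv$,
with the following property. Let $r\le1/K$ be dyadic, let $x_0\in B_1(p)$, and
let $\nu$ be a Borel measure concentrated on $B:=B_r(x_0)\cap B_1(p)$. Assume:
\begin{enumerate}
\item[(i)] $\nu(B)\ge\eta r^k$;
\item[(ii)] $\nu(B_t(z))\le t^k$ for all $z\in X$ and all dyadic $t\in[r/K,r]$;
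\item[(iii)] $a:=r^{-k}\int\cE(y,r)\,d\nu(y)\le1/K$.
\end{enumerate}
Then there is $\ell\in\cF^k$ that is a $(K,Ka)$-splitting at $(x,r)$ for every
$x\in B$.
\end{proposition}

\begin{proof}
Let $Y=\{y\in B:\cE(y,r)\le2a/\eta\}$. By Chebyshev's inequality,
$\nu(Y)\ge\eta r^k/2$. We claim that there is $K_1=K_1(n,\rv,\eta)$ such that,
if the hypotheses hold with $K_1$ in place of $K$, then for some
$y_0,\dots,y_k\in Y$ the functions $\ell^\alpha=(b_{y_\alpha}-b_{y_0})/r$
satisfy
\begin{equation}\label{e:indep}
\|\xi\cdot\ell\|_{x,r}\ge|\xi|/K_1\qquad(x\in B,\ \xi\in\R^k)\,.
\end{equation}
The claim suffices. Indeed, $|\nabla\ell^\alpha|\le4(1+d_x/r)$, and Theorem
\ref{t:sharp} gives
\[
\hD_{x,r}(\xi\cdot\ell)\le C\eta^{-1}a\,|\xi|^2
\le CK_1^2\eta^{-1}a\,\|\xi\cdot\ell\|_{x,r}^2\,.
\]
So we may take $K\ge K_1$ sufficiently large.

Suppose the claim fails for $K_1=i$, for every $i$. Rescaling the
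counterexamples by their radii $r$ gives a blow-up sequence. The measures
$r^{-k}\nu|_Y$ converge weakly to a measure $\nu_\infty$ of mass at least
$\eta/2$, with $\nu_\infty(B_t(z))\le t^k$ for all dyadic $t$. Each point of its
support is a limit of points of $Y$, so it is a vertex of $X_\infty$ by Lemma
\ref{l:pinch}(2). By (R3), $X_\infty=\R^m\times C(Z)$, and the support lies in
$\R^m\times\{o\}$. Affine subspaces of dimension less than $k$ are
$\nu_\infty$-null. Hence the support contains $k+1$ affinely independent points
$(w_\alpha,o)$, $0\le\alpha\le k$.

Approximate these by points of $Y$, and form the corresponding maps $\ell_i$.
They converge locally uniformly to a map $\ell$ with
\[
\ell^\alpha(w,z)=\langle w,w_0-w_\alpha\rangle+{\rm const}\,.
\]
Since \eqref{e:indep} fails, there are points $x_i'\in B$ and unit vectors
$\xi_i\to\xi$ with $\|\xi_i\cdot\ell_i\|_{x_i',1}\to0$. By \eqref{e:P} and the
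lower bound in \eqref{e:gauss}, $\xi\cdot\ell$ is constant. This contradicts
affine independence.
\end{proof}

\section{Nondegeneration of splitting maps}\label{s:nondeg}

\subsection{Functions with small loss}

\begin{lemma}\label{l:limit}
Along a blow-up sequence, let $f_i\in\cF^m$. Suppose that for all $\xi\in\R^m$,
\[
D_{x_i,1}(\xi\cdot f_i)\to0\,,\qquad
\|\xi\cdot f_i\|^2_{x_i,1}\to\langle Q\xi,\xi\rangle\,,
\]
where $Q$ is a positive definite symmetric matrix. Then
$X_\infty=\R^m\times Y$ for some $Y$. If also
$|\nabla f_i^\alpha|\le C(1+d_{x_i})$ with $C$ independent of $i$, then the
splitting can be chosen so that
\[
P_1f_i-P_1f_i(x_i)\longrightarrow Q^{1/2}\pi\qquad\text{locally uniformly}\,,
\]
where $\pi$ is the projection onto $\R^m$.
\end{lemma}

\begin{proof}
Fix $\xi$ and suppress the index $i$. Put $\tau=3/4$, $f=\xi\cdot f_i$,
$g=P_\tau f$ and $F=|\nabla f|$. Let $\omega$ be the probability measure
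$\rho_{1/4}(x_i,\cdot)\,\m$. The hypothesis on $D$ says that
\[
\int\big(e^{2\kappa\tau}P_\tau(F^2)-|\nabla g|^2\big)\,d\omega\longrightarrow0\,.
\]
By \eqref{e:BL}, $\Delta g\to0$ in $L^2(\omega)$. The integrand is also the sum
of
\[
e^{2\kappa\tau}\big(P_\tau(F^2)-(P_\tau F)^2\big)\qquad\text{and}\qquad
(e^{\kappa\tau}P_\tau F)^2-|\nabla g|^2\,.
\]
By \eqref{e:RP}, the first term is at least $c|\nabla P_\tau F|^2$. By
\eqref{e:BE}, the second is at least $(e^{\kappa\tau}P_\tau F-|\nabla g|)^2$. So
both of these tend to $0$ in $L^1(\omega)$. By \eqref{e:P}, the variance of
$P_\tau F$ with respect to $\omega$ tends to $0$, and hence so does that of
$|\nabla g|$. Since $\int|\nabla g|^2d\omega\to\langle Q\xi,\xi\rangle$, we
conclude that
\[
|\nabla g|-\langle Q\xi,\xi\rangle^{1/2}\longrightarrow0\qquad
\text{in }L^2(\omega)\,.
\]
By \eqref{e:P} again, $g-P_1f(x_i)=g-\int g\,d\omega$ is bounded in
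$L^2(\omega)$.

On each ball $B_R(x_i)$, the density of $\omega$ is bounded below independently
of $i$. So by (W), the maps $g_i:=P_\tau f_i-P_1f_i(x_i)$ converge in
$L^2_{\rm loc}$ to a harmonic map $g_\infty$ with
$|\nabla(\xi\cdot g_\infty)|^2\equiv\langle Q\xi,\xi\rangle$ for all $\xi$. Now
(R4), applied to $Q^{-1/2}g_\infty$, gives the splitting, with
$g_\infty=Q^{1/2}\pi$.

Under the additional hypothesis, \eqref{e:growth} bounds the gradient and the
Laplacian of $g_i$ by $C(1+d_{x_i})$. Thus $g_i\to g_\infty$ locally uniformly.
Moreover,
\[
P_1f_i-P_\tau f_i=\int_0^{1/4}P_t\Delta g_i\,dt\,.
\]
On $B_R(x_i)$ the integrand is uniformly bounded. For each fixed $t>0$ it tends
to $0$ uniformly there, by \eqref{e:gauss} and because $\Delta g_i\to0$ in
$L^2_{\rm loc}$. Dominated convergence completes the proof.
\end{proof}

\begin{proposition}[Gap]\label{p:gap}
There is $\gamma=\gamma(n,\rv,\epsilon)\in(0,1/2)$ with the following property.
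If $r\le\gamma$ and $x\in S^k_{\epsilon,\gamma r}$, then there is no
$(k+1)$-dimensional subspace of $\cF$ on which $\|\cdot\|_{x,r}$ is a norm and
$D_{x,r}\le2\gamma\|\cdot\|_{x,r}^2$.
\end{proposition}

\begin{proof}
Otherwise, take counterexamples with $\gamma\to0$, rescale by $r$, and apply
Lemma \ref{l:limit} to orthonormal bases of the subspaces. The limit splits off
$\R^{k+1}$, contrary to Lemma \ref{l:strata}.
\end{proof}

\subsection{Products of contractions}
The point of the next lemma is that the total loss is bounded by $\sum a_j$
rather than by $\sum\sqrt{a_j}$.

\begin{lemma}\label{l:hilbert}
Let $T_j:H_j\to H_{j+1}$, $0\le j\le J+1$, be linear contractions of Hilbert
spaces, and put $D_j(h)=\|h\|^2-\|T_jh\|^2$. Let $0<\gamma<1$ and
$0\le a_j\le\gamma/2$. Assume that for $0\le j\le J$:
\begin{enumerate}
\item[(i)] $H_j$ has no $(k+1)$-dimensional subspace on which
$D_j\le\gamma\|\cdot\|^2$;
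\item[(ii)] there is a $k$-dimensional subspace $E_j\subset H_j$ such that
\[
D_j(h)+D_{j+1}(T_jh)\le a_j\|h\|^2\qquad(h\in E_j)\,.
\]
\end{enumerate}
If $f_0\in E_0$ and $f_{j+1}=T_jf_j$, then
\[
\sum_{j=0}^JD_j(f_j)\le C(\gamma)\,\|f_0\|^2\sum_{j=0}^Ja_j\,.
\]
\end{lemma}

\begin{proof}
We may assume $\|f_0\|=1$, so that $\|f_j\|\le1$. Let $\Pi_j$ be the spectral
projection of $I-T_j^*T_j$ for the interval $[0,\gamma]$, and put
$\Pi_j^\perp=I-\Pi_j$. Then $D_j(h)\ge\gamma\|\Pi_j^\perp h\|^2$ for all $h$,
and $\Pi_j$ has rank at most $k$ by (i). For $h\in E_j$, (ii) gives
\[
\|\Pi_j^\perp h\|^2\le\frac{a_j}\gamma\|h\|^2\le\frac12\|h\|^2\,.
\]
So $\|h\|^2\le2\|\Pi_jh\|^2$ on $E_j$, and $\Pi_j$ maps $E_j$ \emph{onto} its
range. We can therefore write
\[
f_j=h_j+w_j\,,\qquad h_j\in E_j\,,\quad\|h_j\|^2\le2\,,\quad\Pi_jw_j=0\,.
\]
Put $q_j=\|\Pi_j^\perp f_j\|$ and $\beta_j=(2a_j/\gamma)^{1/2}$. Then
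$q_0\le\beta_0$, and $\|w_j\|\le q_j+\beta_j$. Since $\Pi_jw_j=0$, we have
$\|T_jw_j\|\le\sqrt{1-\gamma}\,\|w_j\|$. For $j<J$, (ii) also gives
$\|\Pi_{j+1}^\perp T_jh_j\|\le\beta_j$. Hence
\[
q_{j+1}\le\sqrt{1-\gamma}\;q_j+2\beta_j\,.
\]
Taking $\ell^2$ norms yields $\sum q_j^2\le C(\gamma)\sum a_j$. Finally,
\[
D_j(f_j)\le2D_j(h_j)+2D_j(w_j)\le4a_j+2(q_j+\beta_j)^2\,,
\]
and we sum over $j$.
\end{proof}

\subsection{The Nondegeneration Theorem}

\begin{theorem}[Nondegeneration]\label{t:nondeg}
For each $L\ge1$ there is $\theta=\theta(L)\in(0,1)$, depending also on
$n,\rv,\epsilon$, with the following property. Let $j_0\le j$ with
$r_{j_0}\le\theta$. Let $x,x'\in S^k_{\epsilon,\theta r_j}$ with
$r_{j+1}\le d(x,x')<r_j$. Assume:
\begin{enumerate}
\item[(i)] $\ell$ is an $(L,a_{j_0})$-splitting at $(x,r_{j_0})$;
\item[(ii)] for each $j_0<i\le j$ there is a $(K_i,a_i)$-splitting at $(x,r_i)$,
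for some $K_i$;
\item[(iii)] $\sum_{i=j_0}^ja_i\le\theta$;
\item[(iv)] $\cE(y,r_j)\le\theta$ for some $y\in B_{r_j}(x)$.
\end{enumerate}
Then $u:=P_{r_{j_0}^2}\ell$ satisfies $|u(x)-u(x')|\ge d(x,x')/2L$.
\end{theorem}

\begin{proof}
Take $\theta\le\gamma/2$, with $\gamma$ from Proposition \ref{p:gap}. Let $H_i$
be the completion of $\cF$, modulo null vectors, with respect to
$\|\cdot\|_{x,r_i}$. Let $T_i:H_i\to H_{i+1}$ be the contraction induced by
$P_{3r_i^2/4}$. Since $\cF$ is dense in $H_i$, Proposition \ref{p:gap} gives
hypothesis (i) of Lemma \ref{l:hilbert} for $j_0\le i\le j$. The components of
the given splittings span subspaces $E_i$ that satisfy hypothesis (ii).

Put $f=P_{r_{j_0}^2-r_j^2}\ell$, so that $u=P_{r_j^2}f$. Lemma \ref{l:hilbert}
gives, for all $\xi\in\R^k$,
\begin{equation}\label{e:noloss}
\|\xi\cdot f\|_{x,r_j}^2\ge(1-C\theta)\|\xi\cdot\ell\|_{x,r_{j_0}}^2\,,\qquad
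D_{x,r_j}(\xi\cdot f)\le C\theta\,\|\xi\cdot\ell\|_{x,r_{j_0}}^2\,,
\end{equation}
with $C=C(\gamma)$. By Definition \ref{d:split} and \eqref{e:growth},
\begin{equation}\label{e:bounds}
\frac{|\xi|}L\le\|\xi\cdot\ell\|_{x,r_{j_0}}\le C(n)L|\xi|\,,\qquad
|\nabla(\xi\cdot f)|\le C(n)L|\xi|(1+d_x/r_j)\,.
\end{equation}

Suppose now that the theorem fails along a sequence with $\theta\to0$. Rescale
by $r_j$, and divide $f$ and $u$ by $r_j$. By \eqref{e:noloss} and
\eqref{e:bounds}, Lemma \ref{l:limit} applies to $f$, with $Q\ge L^{-2}I$. Thus
$X_\infty=\R^k\times Y$, and $u-u(x)\to Q^{1/2}\pi$ locally uniformly. By (iv)
and Lemma \ref{l:pinch}(2), $X_\infty$ is a cone, so $Y=C(Z)$ by (R3). By Lemma
\ref{l:strata}, the limits of $x$ and $x'$ both lie in $\R^k\times\{o\}$.
Therefore
\[
|Q^{1/2}\pi(x_\infty)-Q^{1/2}\pi(x'_\infty)|\ge d(x_\infty,x'_\infty)/L\,.
\]
Since $d(x_\infty,x'_\infty)\ge1/2$, the conclusion of the theorem holds far out
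in the sequence. This is a contradiction.
\end{proof}

\section{Proof of the Density Theorem}\label{s:density}

\subsection{Choice of constants}
Choose $c_0=c_0(n)\in(0,1)$ so that every ball of radius $t\le1$ is covered by
at most $1/(2c_0)$ balls of radius $t/4$. Let $C_1=C_1(n)\ge1$ be the constant
in \eqref{e:pack} below. With $K(\cdot)$ from Proposition \ref{p:measure} and
$\theta(\cdot)$ from Theorem \ref{t:nondeg}, define in turn
\[
L:=K(c_0/2)\,,\qquad\eta:=\frac{c_0}{8C_1L^{2k}}\,,\qquad K:=K(\eta)\,.
\]
Then choose a dyadic $\delta$, and finally $\lambda>0$, such that
\begin{equation}\label{e:delta}
2(K+L)\,\delta\le\theta(L)\,,\qquad e^{-\lambda\delta}=\eta\,.
\end{equation}
Let $r$, $\mu$ and $M$ be as in Theorem \ref{t:density}.

\subsection{A ball of almost maximal weighted density}
Put $\Phi_j(y):=\sum_{i=0}^j\cE(y,r_i)$. By Lemma \ref{l:pinch}(1),
$0\le\Phi_j\le\Lambda$. Define
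\[
\widetilde M:=\sup\Big\{r_j^{-k}\int_{B_{r_j}(z)}e^{\lambda\Phi_j}\,d\mu:\
z\in X,\ r\le r_j\le\delta\Big\}\,.
\]
Then $0<M\le\widetilde M\le e^{\lambda\Lambda}M<\infty$. Choose a ball
$B_{r_{j_*}}(z_*)$ on which the quantity in braces exceeds $\widetilde M/2$.
Its $\mu$-measure is at least $\frac12e^{-\lambda\Lambda}Mr_{j_*}^k$. If
$r_{j_*}<2r/\delta$, this proves part (1) of the theorem. So we may assume that
$j_0:=j_*+1$ belongs to
\[
\cJ:=\{j\ge j_0:\ r_j\ge r/\delta\}\,.
\]
This assumption is automatic when $r=0$.

Cover $B_{r_{j_*}}(z_*)$ by balls of radius $r_{j_*}/4$, and take the one of
largest weighted mass. We obtain a Borel set $A\subset S^k_{\epsilon,r}$, any
two points of which are at distance less than $r_{j_0}$, such that the measure
\[
\nu:=\widetilde M^{-1}e^{\lambda\Phi_{j_*}}\,\mu|_A
\qquad\text{satisfies}\qquad\nu(A)\ge c_0r_{j_0}^k\,.
\]
For $j\ge j_0$, put
\[
A_j:=\Big\{y\in A:\ \sum_{i=j_0}^j\cE(y,r_i)\le\delta\Big\}\,.
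\]
Let $z\in X$ and $r\le r_j\le r_{j_0}$. The definition of $\widetilde M$ gives
$\int_{B_{r_j}(z)}e^{\lambda(\Phi_j-\Phi_{j_*})}d\nu\le r_j^k$. Hence, by
\eqref{e:delta},
\begin{equation}\label{e:two}
\nu(B_{r_j}(z))\le r_j^k\,,\qquad\nu(B_{r_j}(z)\setminus A_j)\le\eta\,r_j^k\,.
\end{equation}

\subsection{Summing the pinching}
For $x\in A$ and $j\in\cJ$, put
\[
a_j(x):=r_j^{-k}\int_{A_j\cap B_{r_j}(x)}\cE(y,r_j)\,d\nu(y)\,.
\]
By Fubini's theorem, \eqref{e:two} and the definition of $A_j$,
\[
\int_A\sum_{j\in\cJ}a_j\,d\nu\le
\int_A\ \sum_{j\in\cJ:\ y\in A_j}\cE(y,r_j)\,d\nu(y)\le\delta\,\nu(A)\,.
\]
Therefore the set
\[
A':=\Big\{x\in A:\ \sum_{j\in\cJ}a_j(x)\le2\delta\Big\}
\qquad\text{satisfies}\qquad\nu(A')\ge\tfrac12\nu(A)\,.
\]

\subsection{The map to $\R^k$}
Fix $x_0\in A'$. Since $A\subset B_{r_{j_0}}(x_0)$, \eqref{e:two} gives
$\nu(A_{j_0})\ge\frac12c_0r_{j_0}^k$. Apply Proposition \ref{p:measure} to
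$\nu|_{A_{j_0}}$, with $c_0/2$ in place of $\eta$. Here and below, the
hypotheses on the radius and (ii), (iii) of that proposition follow from
\eqref{e:delta}, \eqref{e:two} and the definitions of $\cJ$ and $A'$. We obtain
a map $\ell$ that is an $(L,2L\delta)$-splitting at $(x,r_{j_0})$ for every
$x\in A$. Put
\[
u:=P_{r_{j_0}^2}\ell:X\to\R^k\,.
\]
By \eqref{e:growth}, $u$ is $C(n)L$-Lipschitz on $A$.

For $x\in A'$, let $t_x$ be the largest $r_j$ with $j\in\cJ$ such that
\[
\nu(B_{r_j}(x))<2\eta\,r_j^k\,,
\]
and put $t_x=0$ if there is none. Since $2\eta\le c_0$, we have $t_x<r_{j_0}$.

Let $x\in A'$, and let $j\in\cJ$ with $r_j>t_x$. By \eqref{e:two},
$\nu(A_j\cap B_{r_j}(x))\ge\eta r_j^k$. So Proposition \ref{p:measure}, applied
to the restriction of $\nu$ to $A_j\cap B_{r_j}(x)$, shows that
\begin{equation}\label{e:exists}
\text{there is a $(K,Ka_j(x))$-splitting at $(x,r_j)$.}
\end{equation}
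The errors of these splittings, together with that of $\ell$, sum to at most
$2(K+L)\delta\le\theta(L)$. Any $y\in A_j\cap B_{r_j}(x)$ has
$\cE(y,r_j)\le\delta$. Also $A\subset S^k_{\epsilon,\delta r_j}$, because
$j\in\cJ$. Thus Theorem \ref{t:nondeg} applies. It gives, for all such $x$ and
$j$,
\begin{equation}\label{e:sep}
|u(x)-u(x')|\ge\frac{d(x,x')}{2L}\qquad
\text{if }x'\in A\text{ and }r_{j+1}\le d(x,x')<r_j\,.
\end{equation}

\subsection{The points of low density}
Let $W:=\{x\in A':t_x>0\}$. If $x\in W$, then \eqref{e:sep} applies to every
$x'\in A$ with $d(x,x')\ge t_x$. Hence
\[
A\cap u^{-1}\big(B_{t_x/2L}(u(x))\big)\subset B_{t_x}(x)\,,
\]
and so
\begin{equation}\label{e:push}
u_*\nu\big(B_{t_x/2L}(u(x))\big)\le2\eta\,t_x^k\,.
\end{equation}
Apply the Vitali covering lemma in $\R^k$. It gives points $x_m\in W$ such that
the balls $B_{t_{x_m}/10L}(u(x_m))$ are disjoint, and the concentric balls five
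times as large cover $u(W)$. The disjoint balls all lie in one ball of radius
$C(n)Lr_{j_0}$. Comparing Lebesgue measures, we get
\begin{equation}\label{e:pack}
\sum_mt_{x_m}^k\le C_1(n)\,L^{2k}r_{j_0}^k\,.
\end{equation}
By \eqref{e:push}, \eqref{e:pack} and the choice of $\eta$,
\[
\nu(W)\le2\eta\,C_1L^{2k}r_{j_0}^k=\tfrac14c_0r_{j_0}^k\le\tfrac14\nu(A)\,.
\]
So the Borel set $G:=A'\setminus W$ satisfies $\nu(G)\ge\frac14\nu(A)>0$. In
particular $\mu(G)>0$.

\subsection{Completing the proof}
Suppose $r>0$. Let $j$ be the largest element of $\cJ$, so that
$r/\delta\le r_j<2r/\delta$. For any $x\in G$ we have $t_x=0$, and so
\[
2\eta\,r_j^k\le\nu(B_{r_j}(x))\le M^{-1}e^{\lambda\Lambda}\mu(B_{r_j}(x))\,.
\]
This proves part (1), with $c=\min\{\delta/2,\ \eta e^{-\lambda\Lambda}\}$.

Suppose $r=0$. Then $\cJ$ contains every $j\ge j_0$, and \eqref{e:sep} shows
that $u$ is bi-Lipschitz on $G$. Let $x\in G$. Up to scaling, every tangent cone
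at $x$ is a limit along a sequence of dyadic radii. By \eqref{e:exists}, there
are splittings at these radii whose errors $Ka_j(x)$ tend to $0$. Apply Lemma
\ref{l:limit} to orthonormal bases of their spans. It shows that the tangent
cone splits off $\R^k$, so the tangent cone is $k$-symmetric by (R1) and (R3).
This proves part (2), and completes the proof of Theorem \ref{t:density}. \qed

\end{document}
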